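\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\fC}{\mathfrak C}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fc}{\mathfrak c}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\tv}{\mathrm{tv}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\DeclareMathOperator{\dist}{dist}
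\DeclareMathOperator{\PGL}{PGL}

\begin{document}

\title{Bounded cutoff windows on all Ramanujan complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lubetzky, Lubotzky and Parzanchevski proved that a collision-free $k$-regular walk on $n$ cells of a Ramanujan complex has cutoff at time $\log_k n$, with a window of $O(\log\log n)$. We show that the window is bounded, on every Ramanujan complex. Even for graphs, this was known only under a logarithmic lower bound on the girth. We then drop the collision-free hypothesis: every irreducible equivariant walk of finite range has cutoff at its entropic time, and simple random walk has a Gaussian profile, for buildings of every type. For the nonbacktracking walk on large $(q+1)$-regular Ramanujan graphs, we show that the worst total-variation distance at time $\log_q n+s$ has order exactly $\sqrt s\,q^{-s/2}$. Thus the bound $O(q^{-s/2})$, which Nestoridi and Sarnak proved for large girth, is false in general. The upper bounds come from interpolating between $L^1$ and $L^2$, one term of the Satake transform at a time.
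\end{abstract}

\maketitle

\section{Introduction}

A connected $(q+1)$-regular graph is Ramanujan if its adjacency eigenvalues, other than $\pm(q+1)$, lie in $[-2\sqrt q,2\sqrt q]$. Lubetzky and Peres~\cite{LP} showed that the nonbacktracking random walk (NBRW) on such a graph with $n$ vertices mixes abruptly at time $\log_q n$, within a window of $O(\log\log n)$ steps. Lubetzky, Lubotzky and Parzanchevski~\cite{LLP} extended this, with the same window, to collision-free walks on Ramanujan complexes. Nestoridi and Sarnak~\cite{NS} obtained a bounded window for graphs whose girth is at least a constant multiple of $\log n$, and Evra, Feigon, Maurischat and Parzanchevski~\cite[Theorem~4.16]{EFMP} did so for biregular graphs under the same assumption. Here we obtain a bounded window in every dimension, with no assumption on the girth.

We work in the setting of~\cite{LLP}. Let $G$ be the group of $F$-points of a simple algebraic group of rank $d\ge1$ over a non-Archimedean local field $F$. Let $\cB$ be its Bruhat--Tits building, $N$ the number of positive roots of the associated reduced root system, and $\cI$ the Iwahori subgroup, that is, the pointwise stabilizer of a chamber $\fc_0$. For a torsion-free cocompact lattice $\Gamma<G$, the quotient $X=\Gamma\backslash\cB$ is a \emph{Ramanujan complex} if
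\begin{equation}\label{eq:ram}
\begin{tabular}{l}
each infinite-dimensional irreducible subrepresentation of $L^2(\Gamma\backslash G)$\\
with a nonzero $\cI$-fixed vector is weakly contained in $L^2(G)$.
\end{tabular}
\end{equation}
Let $\fC$ be a $G$-invariant set of cells, or of ordered cells, of $\cB$, and put $\fX=\Gamma\backslash\fC$ and $n=|\fX|$. A \emph{$k$-regular branching operator} $T$ assigns to each $x\in\fC$ its set $T(x)$ of out-neighbors in a digraph on $\fC$ with all in-degrees and out-degrees equal to $k$. It is \emph{collision-free} if no two distinct directed paths have the same initial vertex and the same terminal vertex. If $T$ is $G$-equivariant, it induces a digraph on $\fX$, possibly with multiple edges, and we write $\dist$ for the directed distance there.

For an irreducible walk on $\fX$ with stationary distribution $\pi$, let $\nu_t^x$ be its law at time $t$ when started from $x$, and set
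\[
D_\tv(t)=\max_x\|\nu^x_t-\pi\|_\tv\,,\qquad \tmix(\delta)=\min\{t: D_\tv(t)\le\delta\}\,.
\]
As in~\cite{LLP}, periodicity is removed by replacing the first step with a uniformly random number of steps in $\{1,\dots,M\}$. We take $M=1$ if the walk is aperiodic, and otherwise $M$ is a suitable constant depending only on $G$.

\begin{maintheorem}\label{thm:main}
There is a constant $C$, depending only on $G$, with the following property. Let $T$ be a $G$-equivariant, collision-free, $k$-regular branching operator on $\fC$, with $k\geq2$. Let $X$ be a Ramanujan complex on which the induced digraph is strongly connected, and consider the random walk along $T$ on $\fX$. Let $t\geq1$ satisfy $u:=\log(k^t/n)\ge0$.
\begin{enumerate}[(i)]
\item We have $D_\tv(t)\le C(1+u)^{2N}e^{-u/2}$. For every $0<\delta<1$,
\[
-\log_k\tfrac1{1-\delta}-C\;\le\;\tmix(\delta)-\log_k n\;\le\;2\log_k\tfrac1\delta+4N\log_k\log\tfrac e\delta+C\,.
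\]
In particular, the walk has cutoff at time $\log_kn$ with a bounded window.
\item For every $1\le p<2$ and $x\in\fX$,
\[
\|\nu_t^x/\pi-1\|_{L^p(\pi)}\le C(2-p)^{-N}(1+u)^Ne^{-u(1-1/p)}\,.
\]
\item For every $x\in\fX$,
\[
\#\{y:\dist(x,y)\ge t+M\}\le C(1+u)^{4N}e^{-u}\,n\,.
\]
Hence all but $\delta n$ cells $y$ satisfy $|\dist(x,y)-\log_kn|\le C\log(2/\delta)$, and the diameter is at most $2\log_kn+C$.
\end{enumerate}
\end{maintheorem}

In~\cite[Theorem~1]{LLP}, both the mixing time and the typical distance are located to within $O(\log\log n)$. For the undirected distance in Ramanujan graphs, a bounded error was already known~\cite{GK,NS}, by way of Chebyshev polynomials of the first kind; see also~\cite{Alt} on the growth of balls around sets.

\begin{example}
The $j$-dimensional geodesic flow on the building of $\PGL_{d+1}(F)$ is collision-free with $k=q^{d+1-j}$, where $q$ is the order of the residue field~\cite[\S5.1]{LLP}. On every Ramanujan quotient where it is irreducible, it therefore mixes at time $(d+1-j)^{-1}\log_qn+O(1)$.
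\end{example}

Collision-free walks are special; for instance, none of them is reversible. Simple random walk (SRW) on Ramanujan graphs has cutoff with a Gaussian profile~\cite{LP}; see~\cite{BL,Oz,Alt} for other proofs and extensions. Chapman and Parzanchevski~\cite{CP} proved cutoff, with a window of $O(\sqrt{\log n})$, for SRW on the vertices of Ramanujan complexes of type $\widetilde A_d$. Our second theorem covers all types and all equivariant walks of finite range.

\begin{maintheorem}\label{thm:general}
Let $P$ be a $G$-equivariant transition kernel on $\fC$ such that each $P(x,\cdot)$ has finite support. Consider a sequence of Ramanujan quotients of $\cB$, with $n\to\infty$, on which the induced walk is irreducible. Then the asymptotic entropy $h$ of the walk on $\fC$ is positive, and the walks on $\fX$ have cutoff at time $h^{-1}\log n$. More precisely, there is $\sigma=\sigma(P)\ge0$ such that the following hold.
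\begin{enumerate}[(i)]
\item If $\sigma>0$, then for every $a\in\mathbb R$, with $Z$ a standard normal variable,
\[
D_\tv\bigl(\lfloor h^{-1}\log n+a\sqrt{\log n}\rfloor\bigr)\longrightarrow\P\bigl(Z>a\,h^{3/2}/\sigma\bigr)\,.
\]
\item If $\sigma=0$, then $\tmix(\delta)=h^{-1}\log n+O(\log\log n)$ for each fixed $0<\delta<1$.
\end{enumerate}
Case (i) occurs whenever $P(x,y)>0$ implies $P(y,x)>0$; for example, for SRW on the $1$-skeleton or on the chambers.
\end{maintheorem}

It is natural to hope that the polynomial factor in Theorem~\ref{thm:main}(i) is an artifact, and that $D_\tv(t)\le C\sqrt{n/k^t}$. For graphs of logarithmic girth this is the bound of~\cite[Theorem~1.1]{NS}. We show that it is false in general, and find the correct order for graphs. Following~\cite{NS}, we observe the NBRW at the vertices. For a graph $\cG$ on $n$ vertices, let $D_\cG(s)$ be the largest, over starting vertices, of the total-variation distance between the uniform distribution and the endpoint of a uniform nonbacktracking path of length $\lceil\log_qn\rceil+s$.

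\begin{maintheorem}\label{thm:graphs}
For each integer $q\ge2$ there are $c,C>0$ such that the following hold for every integer $s\ge1$, where $\cG$ ranges over simple non-bipartite $(q+1)$-regular Ramanujan graphs.
\begin{enumerate}[(i)]
\item Always $D_\cG(s)\le Cs\,q^{-s/2}$. If the girth exceeds $s$, then $D_\cG(s)\le Cq^{-s/2}$.
\item We have
\[
c\,\sqrt s\,q^{-s/2}\;\le\;\limsup_{n\to\infty}\ \sup_{|\cG|=n}D_\cG(s)\;\le\;C\sqrt s\,q^{-s/2}\,.
\]
\item If total variation is replaced by the $L^2(\pi)$-distance, the $\limsup$ in (ii) is infinite.
\end{enumerate}
\end{maintheorem}

\begin{remark}
When $q$ is a prime power, each such $\cG$ is a Ramanujan complex for $\PGL_2(F)$, with $\Gamma$ a Schottky group (see~\cite{Lub} and~\cite[\S4]{LLP}). The NBRW on directed edges is collision-free, and the walk on vertices is a projection of it. So in Theorem~\ref{thm:main} the term $\log_k\log(e/\delta)$ cannot be deleted, and $p=2$ must be excluded. We do not determine the best power of $1+u$ in higher rank, nor the exact window in Theorem~\ref{thm:general}(ii). Theorem~\ref{thm:graphs}(iii) concerns the worst starting vertex, and does not bear on the averaged variance conjecture of~\cite{NS}.
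\end{remark}

The arguments of~\cite{LP,LLP,NS} bound the $L^2$-distance, which by Theorem~\ref{thm:graphs}(iii) cannot give a bounded window at $\log_k n$ in general. We instead expand the average over a sphere of $\cB$ in the operators whose Satake transforms are monomial symmetric functions, the analogs of Chebyshev polynomials of the first kind. These operators have bounded $L^2$-norms on the tempered spectrum. Their $L^1$-norms decay geometrically as one moves down from the leading term. After interpolation, the expansion therefore converges in $L^p$ for each $p<2$, uniformly in the radius. On the tree itself, the absence of a polynomial factor for $p<2$ is a classical feature of the Kunze--Stein phenomenon (see~\cite{CMS}), and $L^p$ methods for quotients of buildings were developed by Kamber~\cite{Kam}. A reader interested only in graphs will find the argument in a few lines at the start of~\S\ref{sec:graphs}.

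The lower bounds in Theorem~\ref{thm:graphs} are obtained by planting an almost critical subgraph in a random regular graph. Using the edge rigidity and universality theorems of Huang, McKenzie and Yau~\cite{HMY}, we show that the result can be kept exactly Ramanujan.

\section{Spectrum of spherical operators}\label{sec:spherical}

Throughout \S\S\ref{sec:spherical}--\ref{sec:cf}, the letter $C$ and the constants implicit in $\asymp$ depend only on $G$. We first recall some standard structure theory; see~\cite{Gar,Tits79}.

Let $G^0$ be the type-preserving subgroup of $G$, which is normal and of finite index. Fix an apartment containing $\fc_0$, with stabilizer $\mathcal N$ in $G^0$ and affine Weyl group $W=\mathcal N/(\mathcal N\cap\cI)$. Then $G^0=\coprod_{w\in W}\cI w\cI$. Put $q_w=|\cI w\cI/\cI|$, and let $\mu_w$ be the uniform probability measure on $\cI w\cI$. If $\ell(ww')=\ell(w)+\ell(w')$, then $q_{ww'}=q_wq_{w'}$ and $\mu_{ww'}=\mu_w*\mu_{w'}$.

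Take a special vertex of $\fc_0$ as the origin, and let $K$ be its stabilizer in $G^0$. Then $W=\Lambda\rtimes W_0$, where $W_0$ and $\Lambda$ are the Weyl group and the coroot lattice of a reduced root system $\Phi$. The walls of the apartment are $\{\alpha=j\}$ for $\alpha\in\Phi$ and $j\in\mathbb Z$. Let $q_\alpha+1$ and $q'_\alpha+1$ be the numbers of chambers on a panel in $\{\alpha=0\}$ and in $\{\alpha=1\}$, respectively. These can differ only for the long roots in type $\widetilde C_d$ ($d\ge1$), where changing the type of the special vertex interchanges them. We choose the origin so that $q_\alpha\ge q'_\alpha$; this is Macdonald's ``standard case''. Set
\[
\rho=\tfrac14\sum_{\alpha>0}\log(q_\alpha q'_\alpha)\,\alpha\,.
\]
This linear functional is positive on the positive coroots and on the nonzero dominant vectors. Write $\Lambda^+$ for the set of dominant elements of $\Lambda$, and $\xi\le\lambda$ if $\lambda-\xi$ is a sum of positive coroots.

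We have $G^0=\coprod_{\lambda\in\Lambda^+}Kt_\lambda K$, where $t_\lambda$ is the translation by $\lambda$. Let $s_\lambda$ be the uniform probability measure on $Kt_\lambda K$. For $w\in W_0t_\lambda W_0$,
\begin{equation}\label{eq:dom}
q_w\asymp|Kt_\lambda K/K|\asymp e^{2\rho(\lambda)}\,,\qquad\text{and hence}\qquad\mu_w\le Cs_\lambda\,.
\end{equation}

For a compactly supported measure $\mu$ on $G^0$, let $\|\mu\|_1$ be the total mass of $|\mu|$, and let $\|\mu\|_\reg$ be the norm of convolution by $\mu$ on $L^2(G^0)$. We use the Satake isomorphism together with Macdonald's explicit and Plancherel formulas, in the following form. Elements of the group algebra $\mathbb C[\Lambda]$ are written as sums of monomials $z^\xi$.

\begin{theorem}[{\cite[Chapters 3--5]{Mac}; see also~\cite{Par06}}]\label{thm:mac}
There are a subgroup $B<G^0$, the intersection of $G^0$ with a minimal parabolic, such that $G^0=BK$, and a homomorphism $H:B\to\Lambda$ trivial on compact subgroups, with the following properties. Extend $H$ to $G^0$ by $H(bk)=H(b)$. The map
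\[
\mu\longmapsto\widehat\mu=\int e^{-\rho(H(g))}z^{H(g)}\,d\mu(g)
\]
is an isomorphism from the algebra of compactly supported bi-$K$-invariant measures onto $\mathbb C[\Lambda]^{W_0}$. With $a_\alpha=(q_\alpha q'_\alpha)^{-1/2}$ and $b_\alpha=(q'_\alpha/q_\alpha)^{1/2}$,
\begin{equation}\label{eq:mac}
\widehat s_\lambda=\frac{e^{-\rho(\lambda)}}{\sum_{w\in W_0}q_w^{-1}}\sum_{w\in W_0}w\Biggl(z^\lambda\prod_{\alpha>0}\frac{(1-a_\alpha z^{-\alpha^\vee})(1+b_\alpha z^{-\alpha^\vee})}{1-z^{-2\alpha^\vee}}\Biggr)\,.
\end{equation}
Moreover, $\|\mu\|_\reg$ is the maximum of $|\widehat\mu|$ over the unitary characters of $\Lambda$.
\end{theorem}

Define $c_{\lambda\xi}$ by $\widehat s_\lambda=e^{-\rho(\lambda)}\sum_{\xi\in\Lambda}c_{\lambda\xi}z^\xi$. Equivalently,
\begin{equation}\label{eq:horo}
s_\lambda(\{H=\xi\})=c_{\lambda\xi}\,e^{-\rho(\lambda-\xi)}\,.
\end{equation}
In particular $c_{\lambda\xi}\ge0$, and $c_{\lambda\lambda}>0$.

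\begin{lemma}\label{lem:coef}
Let $\lambda\in\Lambda^+$. Then $c_{\lambda\xi}=0$ unless $\xi\le\lambda$, and for $0<\theta\le1$,
\[
\sum_{\xi\in\Lambda}c_{\lambda\xi}\,e^{-\theta\rho(\lambda-\xi)}\le C\theta^{-N}\,.
\]
\end{lemma}

\begin{proof}
The $w$-th summand in~\eqref{eq:mac} is $z^{w\lambda}$ times a product with one factor for each positive root $\alpha$. In terms of $y=z^{-\alpha^\vee}$, that factor is
\[
\frac{(1-a_\alpha y)(1+b_\alpha y)}{1-y^2}\qquad\text{or}\qquad\frac{(a_\alpha-y)(b_\alpha+y)}{1-y^2}\,,
\]
according as $\alpha$ or $-\alpha$ is the image of a positive root under $w$. Either one is a power series in $y$ with bounded coefficients. Expand all the summands in this way. Since $w\lambda\le\lambda$, only exponents $\xi\le\lambda$ occur, and the sum in the statement is at most $C\prod_{\alpha>0}\sum_{j\ge0}e^{-\theta j\rho(\alpha^\vee)}\le C\theta^{-N}$.
\end{proof}

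For $\xi\in\Lambda^+$, let $m_\xi$ be the bi-$K$-invariant signed measure with $\widehat m_\xi=\sum_{\eta\in W_0\xi}z^\eta$. By the $W_0$-invariance of $\widehat s_\lambda$,
\begin{equation}\label{eq:expand}
s_\lambda=e^{-\rho(\lambda)}\sum_{\xi\in\Lambda^+}c_{\lambda\xi}\,m_\xi\,.
\end{equation}

\begin{lemma}\label{lem:norms}
For $\xi\in\Lambda^+$ we have $\|m_\xi\|_\reg\le|W_0|$ and $\|m_\xi\|_1\le Ce^{\rho(\xi)}$. For $w\in W$ we have $\|\mu_w\|_\reg\le C(1+\log q_w)^Nq_w^{-1/2}$.
\end{lemma}

\begin{proof}
The first bound follows from the last assertion of Theorem~\ref{thm:mac}. Normalize Haar measure so that $K$ has volume $1$. The density of $m_\xi$ is $m_\xi*\one_K$, so its $L^2$-norm is at most $|W_0|$. The system~\eqref{eq:expand} is triangular, so $m_\xi$ is supported on the union of the sets $Kt_\lambda K$ with $\lambda\le\xi$. This union has volume at most $C\sum_{\lambda\le\xi}e^{2\rho(\lambda)}\le Ce^{2\rho(\xi)}$, and Cauchy--Schwarz gives the second bound.

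Lemma~\ref{lem:coef} with $\theta=1/(1+\rho(\lambda))$ shows that $\sum_{\xi\in\Lambda^+}c_{\lambda\xi}\le C(1+\rho(\lambda))^N$. Hence $\|s_\lambda\|_\reg\le C(1+\rho(\lambda))^Ne^{-\rho(\lambda)}$ by~\eqref{eq:expand}. The norm $\|\cdot\|_\reg$ is monotone on positive measures, so the third bound follows from~\eqref{eq:dom}.
\end{proof}

\section{Collision-free walks on Ramanujan complexes}\label{sec:cf}

Let $X=\Gamma\backslash\cB$ be a Ramanujan complex, and let $\Omega=\Gamma\backslash\Gamma G^0$ carry its $G^0$-invariant probability measure. For a function $f$ on $\Omega$ and a measure $\mu$ on $G^0$, put
\[
(f\mu)(\omega)=\int f(\omega g^{-1})\,d\mu(g)\,,\qquad\Pi f=f-\int_\Omega f\,.
\]
If $f$ is the density of a random point $\omega$, and $g\sim\mu$ is independent of $\omega$, then $f\mu$ is the density of $\omega g$. The Ramanujan property enters only through the following lemma. As usual, $1/p+1/p'=1$.

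\begin{lemma}\label{lem:RT}
Let $\mu$ be a compactly supported bi-$\cI$-invariant measure on $G^0$, let $1\le p\le2$, and put $\theta=2/p-1$. Then
\[
\|(\Pi f)\mu\|_p\le2\,\|\mu\|_1^{\theta}\,\|\mu\|_\reg^{1-\theta}\,\|f\|_p\,.
\]
\end{lemma}

\begin{proof}
The case $p=1$ is clear, so by the Riesz--Thorin theorem it suffices to treat $p=2$. Averaging over $\cI$, we may assume that $f$ is $\cI$-invariant. Extend $\Pi f$ by zero to $\Gamma\backslash G$. It is orthogonal to all $G^0$-invariant functions.

A finite-dimensional irreducible representation with an $\cI$-fixed vector has an open kernel. By Tits' simplicity theorem~\cite{Tits64}, this kernel contains the subgroup $G^+$ generated by the unipotent radicals. Since $G^0=G^+\cI$, the $\cI$-fixed vectors of such a representation are $G^0$-fixed. Thus $\Pi f$ lies in the sum of the representations described in~\eqref{eq:ram}. By weak containment, $\mu$ acts there with norm at most $\|\mu\|_\reg$.
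\end{proof}

\begin{proposition}\label{prop:Lp}
For $1\le p<2$, $\lambda\in\Lambda^+$ and $w\in W$,
\begin{align}
\|(\Pi f)s_\lambda\|_p&\le C(2-p)^{-N}e^{-2\rho(\lambda)/p'}\|f\|_p\,,\label{eq:sphere}\\
\|(\Pi f)\mu_w\|_p&\le C(1+\log q_w)^Nq_w^{-1/p'}\|f\|_p\,.\label{eq:crude}
\end{align}
\end{proposition}

\begin{proof}
Let $\theta=2/p-1$, so that $\theta\asymp2-p$ and $1-\theta=2/p'$. Lemmas~\ref{lem:norms} and~\ref{lem:RT} give~\eqref{eq:crude}, and also $\|(\Pi f)m_\xi\|_p\le Ce^{\theta\rho(\xi)}\|f\|_p$. Inserting the latter in~\eqref{eq:expand},
\[
\|(\Pi f)s_\lambda\|_p\le Ce^{-(1-\theta)\rho(\lambda)}\sum_\xi c_{\lambda\xi}\,e^{-\theta\rho(\lambda-\xi)}\,\|f\|_p\,.
\]
Lemma~\ref{lem:coef} now yields~\eqref{eq:sphere}.
\end{proof}

We use~\eqref{eq:sphere} to travel up to volume $n$, and the weaker bound~\eqref{eq:crude} for the remaining distance.

Call the image in $\fX$ of a $\Gamma G^0$-orbit in $\fC$ a \emph{class}. There are at most $C$ classes, and we take $M=\lfloor C\rfloor!$ for periodic walks. Since $\Gamma$ acts freely on cells, each class has size $\asymp|\Omega/\cI|\asymp n$. An equivariant kernel induces a Markov chain on the classes. It also maps the uniform measure on a class to the corresponding mixture of uniform measures on classes, since it preserves $\Gamma G^0$-invariance of measures on $\fC$.

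If $O\subset\fC$ is an orbit of a conjugate of $\cI$, let $\nu_O$ be the image in $\fX$ of the uniform probability measure on $O$. Let $\pi_O$ be the uniform measure on the class that supports $\nu_O$.

\begin{proposition}\label{prop:orbit}
If $|O|=e^un$ with $u\ge0$, then for $1\le p<2$,
\begin{equation}\label{eq:orbitp}
\|\nu_O/\pi_O-1\|_{L^p(\pi_O)}\le C(2-p)^{-N}(1+u)^Ne^{-u/p'}\,.
\end{equation}
In particular,
\begin{equation}\label{eq:orbittv}
\|\nu_O-\pi_O\|_\tv\le C(1+u)^{2N}e^{-u/2}\,.
\end{equation}
\end{proposition}

\begin{proof}
Write $O=g\cI w\tau$ with $g\in G^0$, $w\in W$, and $\tau$ a (possibly ordered) face of $\fc_0$. Then $|O|\le q_w\le C|O|$. Let $f$ be the density of the uniform measure on $\Gamma g\cI\subset\Omega$, so that $\|f\|_p\le Cn^{1/p'}$. The map $\omega\mapsto\omega\tau$ sends the invariant measure on $\Omega$ to $\pi_O$, and the measure with density $f\mu_w$ to $\nu_O$. By Jensen's inequality it suffices to bound $\|f\mu_w-1\|_p$.

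Cut a reduced word for $w$ to get $w=w_1w_2$, with lengths adding and $n\le q_{w_1}\le Cn$. Then $q_{w_2}\asymp e^u$. Let $\lambda\in\Lambda^+$ be such that $w_1\in W_0t_\lambda W_0$. Since $f\ge0$, it follows from~\eqref{eq:dom} and~\eqref{eq:sphere} that
\[
\|f\mu_{w_1}\|_p\le C\|fs_\lambda\|_p\le C\bigl(1+\|(\Pi f)s_\lambda\|_p\bigr)\le C(2-p)^{-N}\,.
\]
As $f\mu_w-1=(\Pi(f\mu_{w_1}))\mu_{w_2}$, the bound~\eqref{eq:crude} gives~\eqref{eq:orbitp}. For~\eqref{eq:orbittv}, take $p=2-1/(1+u)$, for which $u/p'\ge u(p-1)/2\ge(u-1)/2$.
\end{proof}

It remains to see that a collision-free walk is spread over a single orbit. The argument is the commuting translations argument of~\cite[\S4 and \S5.2]{LLP}, applied to paths of any length.

\begin{lemma}\label{lem:single}
Under the hypotheses of Theorem~\ref{thm:main}, for all $x\in\fC$ and $t\ge1$, the set $T^t(x)$ has size $k^t$ and is a single orbit of any conjugate of $\cI$ that fixes $x$.
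\end{lemma}

\begin{proof}
We may assume that the conjugate is $\cI$, so that $x$ is a face of $\fc_0$. The set $T^t(x)$ is $\cI$-invariant, and it has size $k^t$ because $T$ is collision-free.

Let $y_1,y_2\in T^t(x)$. By strong connectivity of the quotient, the path from $x$ to $y_i$ extends to a path ending at $\gamma_ix$ for some $\gamma_i\in\Gamma$. Appending its translates by powers of $\gamma_i$, we extend it further to end at $g_ix$ with $g_i\in G^0$. Write $g_i\in b_in_i\cI$ with $b_i\in\cI$ and $n_i\in\mathcal N$. Applying $b_i^{-1}$ gives a path $P_i$ from $x$ to $n_ix$ whose $t$-th step lands at $b_i^{-1}y_i$.

For $m=|W_0|$, the elements $n_1^m$ and $n_2^m$ act on the apartment by translations, so $n_1^mn_2^mx=n_2^mn_1^mx$. Concatenating translates of $P_1$ and $P_2$ gives two paths from $x$ to this cell, one beginning with $P_1$ and the other with $P_2$. They must coincide, whence $b_1^{-1}y_1=b_2^{-1}y_2$.
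\end{proof}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:main}}}]
Let $P$ be the unmodified kernel on $\fX$; its stationary distribution $\pi$ is uniform. Lift $x$ to $\fC$ and put $O=T^t(x)$. By Lemma~\ref{lem:single}, $O$ is an Iwahori orbit of size $e^un$, and $P^t(x,\cdot)=\nu_O$.

The same lemma shows that $T$ maps each class into a single class. By strong connectivity it permutes the classes cyclically, so their number divides $M$. Hence $\frac1M\sum_{j<M}\pi_OP^j=\pi$, and
\[
\nu^x_t-\pi=\frac1M\sum_{j=0}^{M-1}(\nu_O-\pi_O)P^j\,.
\]
The kernel $P$ contracts the $L^p(\pi)$-norms of densities, and $\pi_O\asymp\pi$ on the support of $\pi_O$. So~\eqref{eq:orbitp} gives~(ii), and~\eqref{eq:orbittv} gives the upper bounds in~(i). The measure $\nu_t^x$ is supported on at most $k^{t+M}$ cells. Thus $D_\tv(t)\ge1-k^{t+M}/n$ for all $t$, which is the lower bound in~(i).

If $\dist(x,y)\ge t+M$, then $\nu^x_t(y)=0$. The proportion of such $y$ is therefore at most $\|\nu_t^x/\pi-1\|^p_{L^p(\pi)}$, and (ii) with $p=2-1/(1+u)$ gives the first claim of~(iii). The second follows, since at most $2k^r$ cells lie within distance $r$ of $x$. Finally, the reversal of $T$ satisfies the same hypotheses. So for any $x$ and $y$, more than half of the cells are within distance $\log_kn+C$ from $x$, and more than half are within that distance to $y$. This bounds the diameter.
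\end{proof}

\section{General equivariant walks on Ramanujan complexes}\label{sec:general}

As in~\cite{LP,CP}, we condition on the sphere in which the lifted walk lies. Constants may now depend on $P$. Let $(\widetilde Y_t)$ be the unmodified walk on $\fC$, started from $x$. Choose a conjugate $\cI'$ of $\cI$ that fixes $x$, and set
\[
O_t=\cI'\,\widetilde Y_t\,,\qquad L_t=\log|O_t|\,.
\]
Given $O_t$, the cell $\widetilde Y_t$ is uniform on $O_t$. A different choice of $\cI'$ changes $L_t$ by $O(1)$, since $\cI'$ has bounded index in the stabilizer of $x$. By~\eqref{eq:dom},
\begin{equation}\label{eq:count}
\#\{y\in\fC:\log|\cI'y|\le A\}\le C(1+A)^de^A\qquad(A\ge0)\,.
\end{equation}

The next lemma is a limit theorem of a familiar kind (compare~\cite{Par07,BQ}). We include a proof in the form we need.

\begin{lemma}\label{lem:clt}
Under the hypotheses of Theorem~\ref{thm:general}, there are $h>0$ and $\sigma\ge0$ such that, for every $x$, the variable $(L_t-ht)/\sqrt t$ converges in law to $\sigma Z$. If $\sigma=0$, then $L_t-ht$ is tight. The constant $h$ is the asymptotic entropy of $(\widetilde Y_t)$, and $\sigma>0$ if the support of $P$ is symmetric.
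\end{lemma}

\begin{proof}
Since $G^0=BK$, the set $B\backslash\fC$ is finite, and has representatives $z_i=k_i\tau_i$ with $k_i\in K$ and $\tau_i$ a face of $\fc_0$. Define $\beta:\fC\to\mathbb R$ by $\beta(bz_i)=2\rho(H(b))$. This is well defined because stabilizers are compact. For $b\in B$, $g\in G^0$ and a face $\tau$ of $\fc_0$,
\[
\beta(by)=\beta(y)+2\rho(H(b))\,,\qquad\beta(g\tau)=2\rho(H(g))+O(1)\,.
\]
So $B\widetilde Y_t$ is a finite Markov chain, and given the past, the joint law of its next state and of the next increment of $\beta(\widetilde Y_t)$ depends only on its current state.

Fix a closed communicating class of this chain. Its image in $G\backslash\fC$ is closed, hence is everything, because the walk on $\fX$ is irreducible. After translating $x$ by an element of $G$, we may thus assume that $x=z_i$ lies over this class, and that $\cI'=k_i\cI k_i^{-1}\subset K$. Let $h$ be the stationary mean of the increments. Solving the Poisson equation of the finite chain gives
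\begin{equation}\label{eq:mart}
\beta(\widetilde Y_t)=ht+\mathcal M_t+O(1)\,,
\end{equation}
where $\mathcal M_t$ is a martingale with bounded increments and $\mathcal M_0=0$. Its conditional variances are a function of the current state; let $\sigma^2$ be their stationary mean. By the martingale central limit theorem, $\mathcal M_t/\sqrt t$ converges in law to $\sigma Z$. If $\sigma=0$, then $\mathcal M_t\equiv0$.

We now compare $\beta(\widetilde Y_t)$ with $L_t$. Condition on $O_t=\cI'g\tau$, where $g\in Kt_\lambda K$. Then $L_t=2\rho(\lambda)+O(1)$, and $\widetilde Y_t$ has the law of $\kappa g\tau$ with $\kappa$ uniform in $\cI'$. The law of $\kappa$ is at most $[K:\cI]$ times the uniform measure on $K$. So~\eqref{eq:horo} gives $\P(H(\kappa g)=\xi)\le Cc_{\lambda\xi}e^{-\rho(\lambda-\xi)}$. By Lemma~\ref{lem:coef} with $\theta=\frac12$, the nonnegative variable $\rho(\lambda-H(\kappa g))$ has a bounded exponential moment. Therefore
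\[
\E\,|L_t-\beta(\widetilde Y_t)|\le C\qquad\text{for all }t\,.
\]
Together with~\eqref{eq:mart}, this proves the limit law and the tightness, and shows that $\E L_t=ht+O(1)$. The orbit $O_t$ takes $O(t^d)$ values, so the entropy of $\widetilde Y_t$ is $\E L_t+O(\log t)$. This identifies $h$.

Since $L_t\ge0$, we have $h\ge0$, and $h=0$ would force $\sigma=0$. In that case $L_t$ would be tight. By~\eqref{eq:count}, a fixed finite set would then contain $\widetilde Y_t$ with probability at least $\frac12$ for every $t$. Averaging over time, its image in each $\fX$ would have stationary measure at least $\frac12$. But $\pi$ is a mixture of uniform measures on classes, so $\max_y\pi(y)\le C/n\to0$. Hence $h>0$.

Finally, if the support of $P$ is symmetric, then for every $t$ the walk has positive probability of alternating between two cells up to time $t$. This is incompatible with~\eqref{eq:mart} if $\mathcal M_t\equiv0$ and $h>0$.
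\end{proof}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:general}}}]
The modified walk at time $t$ is the unmodified walk at an independent time $t'$, uniform on $\{t,\dots,t+M-1\}$. Thus $\nu^x_t=\E\,\nu_{O_{t'}}$.

The chain on classes is irreducible and its period divides $M$. It depends only on the subgroup $\Gamma G^0$, so it is one of finitely many chains. Consequently $\|\E\,\pi_{O_{t'}}-\pi\|_\tv\le\varepsilon(t)$, where $\varepsilon(t)\to0$ as $t\to\infty$, uniformly in $X$. By~\eqref{eq:orbittv}, for every $u\ge0$,
\[
\|\nu^x_t-\pi\|_\tv\le\P(L_{t'}<\log n+u)+Ce^{-u/3}+\varepsilon(t)\,.
\]
For the opposite inequality, apply~\eqref{eq:count} with $A=\log n-(d+1)\log\log n$. The image in $\fX$ of the set counted there has $\pi$-measure $O(1/\log n)$, so
\[
\|\nu^x_t-\pi\|_\tv\ge\P\bigl(L_{t'}\le\log n-(d+1)\log\log n\bigr)-O(1/\log n)\,.
\]
Take $u=\log\log n$. If $\sigma>0$ and $t=\lfloor h^{-1}\log n+a\sqrt{\log n}\rfloor$, then by Lemma~\ref{lem:clt} both bounds tend to $\P(ah+\sigma h^{-1/2}Z<0)$. The convergence is uniform in $x$, since $G\backslash\fC$ is finite. This proves~(i). If $\sigma=0$, the same two bounds and the tightness of $L_t-ht$ prove~(ii).
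\end{proof}

\section{Nonbacktracking walks on Ramanujan graphs}\label{sec:graphs}

In this section $c,C>0$ depend only on $q$. Let $A$ be the adjacency matrix of a non-bipartite $(q+1)$-regular Ramanujan graph $\cG$ on $n$ vertices. Let $A_t(x,y)$ count the nonbacktracking paths of length $t$ from $x$ to $y$, so that the rows of $A_t$ sum to $S_t=(q+1)q^{t-1}$ for $t\geq1$. Let $\Pi$ be the projection onto functions of mean zero. Norms are taken with respect to counting measure.

Let $U_t$ be the polynomial in $A$ whose value at $2\sqrt q\cos\vartheta$ is $\sin((t+1)\vartheta)/\sin\vartheta$, with $U_{-1}=0$. It is classical (see~\cite[\S4]{NS}) that
\begin{equation}\label{eq:cheb}
q^{t/2}U_t=\sum_{0\le j\le t/2}A_{t-2j}\,,\qquad A_t=q^{t/2}\bigl(U_t-q^{-1}U_{t-2}\bigr)\quad(t\geq1)\,.
\end{equation}
Since $\|\Pi U_t\|_{2\to2}\le t+1$, we have
\begin{equation}\label{eq:return}
A_t(x,x)\le2(t+1)q^{t/2}+S_t/n\,.
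\end{equation}

\subsection{Upper bounds}
For $0\le2m\le t$, the identity
\[
\sin((t+1)\vartheta)-\sin((t-2m+1)\vartheta)=2\cos((t-m+1)\vartheta)\sin(m\vartheta)
\]
gives $\|\Pi(U_t-U_{t-2m})\delta_x\|_2\le2\|\Pi U_{m-1}\delta_x\|_2$. On the other hand, $\|U_{t-2m}\delta_x\|_1\le Cq^{t/2-m}$ by~\eqref{eq:cheb}. By Cauchy--Schwarz,
\[
\|\Pi U_t\delta_x\|_1\le Cq^{t/2-m}+2\sqrt n\,\|\Pi U_{m-1}\delta_x\|_2\,.
\]
Apply this at $t=\lceil\log_qn\rceil+s$ and at $t-2$, with $m=\lfloor s/2\rfloor$. Using~\eqref{eq:cheb} again, we obtain
\begin{equation}\label{eq:graphup}
D_\cG(s)\le Cq^{-s/2}\Bigl(1+\max_x\|\Pi U_{m-1}\delta_x\|_2\Bigr)\,.
\end{equation}
The norm on the right is at most $m$, which already gives a bounded window. To do better, use $U_{m-1}^2=\sum_{j<m}U_{2j}$ and~\eqref{eq:cheb} to get
\begin{equation}\label{eq:loops}
\|\Pi U_{m-1}\delta_x\|_2^2\le U_{m-1}^2(x,x)=\sum_{j<m}q^{-j}\sum_{i\le j}A_{2i}(x,x)\,.
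\end{equation}

\begin{lemma}\label{lem:loops}
For each $\ell$ there is $n_0(\ell,q)$ such that $A_\ell(x,x)\le Cq^{\ell/2}$ for all $x$ whenever $n\ge n_0$.
\end{lemma}

\begin{proof}
For directed edges $a,b$ leaving the same vertex $x$, let $M_\ell(a,b)$ count the nonbacktracking paths of length $\ell$ that begin with $a$ and end with the reversal of $b$. If $a\ne b$, concatenation gives
\[
M_\ell(a,b)^r\le A_{r\ell}(x,x)\,,\qquad\bigl(M_\ell(a,a)M_\ell(b,b)\bigr)^r\le A_{2r\ell}(x,x)\,.
\]
Choose $r$ with $4r\ell+3\le2^r$, and suppose that $n\ge S_{2r\ell}$. By~\eqref{eq:return}, at each vertex all the numbers $M_\ell(a,b)$ are at most $2q^{\ell/2}$, with the possible exception of one diagonal entry. We may assume the same for all smaller lengths.

Put $m_\ell=q^{-\ell/2}\max_aM_\ell(a,a)$, the maximum being over all directed edges. Then $m_1=m_2=0$. For $\ell\ge3$, deleting the first and last steps expresses $M_\ell(a,a)$ as a sum of $q^2$ numbers $M_{\ell-2}(b,b')$ at the head of $a$. Hence $m_\ell\le m_{\ell-2}/q+2q$, and $m_\ell\le4q$ by induction. Summing over $a$ and $b$ finishes the proof.
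\end{proof}

\begin{proof}[\textbf{\emph{Proof of the upper bounds in Theorem~\ref{thm:graphs}}}]
The first bound in (i) was noted after~\eqref{eq:graphup}. If the girth exceeds $s$, the right side of~\eqref{eq:loops} is at most $2$. If $n$ is large in terms of $s$, it is at most $Cm$ by Lemma~\ref{lem:loops}. Now apply~\eqref{eq:graphup}.
\end{proof}

\subsection{An almost critical graph}
In $K_{2,q+1}$, the number of nonbacktracking paths of length $j$ grows like $q^{j/2}$, the largest rate that Lemma~\ref{lem:loops} allows. Planting this graph to defeat vertex expansion goes back to Kahale~\cite{Kah}; see also~\cite{MM,KK}. We need a strictly subcritical substitute, which we tune by a greedy expansion in the manner of Shearer~\cite{She}.

Given a finite graph $\cH$ with degrees at most $q+1$, let $\cH^*$ be the $(q+1)$-regular graph obtained by attaching infinite trees to it. Call the directed edges from $\cH$ to $\cH^*\setminus\cH$ \emph{exits}. Let $\Delta_\cH$ be the diagonal matrix of degrees in $\cH$.

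\begin{lemma}\label{lem:core}
For every $L\ge3$ there are a finite simple connected graph $\cH$, with degrees at most $q+1$, and a vertex $x_0$ of $\cH$, such that:
\begin{enumerate}[(a)]
\item both matrices $(q-1)I+\Delta_\cH\mp\sqrt q\,A_\cH$ are positive definite;
\item there is a set $J\subset\{1,\dots,L+3\}$ of size $\lfloor L/3\rfloor$ such that, for each $j\in J$, some exit $a_j$ is the last edge of at least $cq^{j/2}$ nonbacktracking paths of length $j$ from $x_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $f(\zeta)=\zeta/(q-(q-1)\zeta)$ maps $(0,\frac12]$ bijectively onto $(0,\frac1{q+1}]$. Starting from $\zeta_0=1$, define integers $j_i\ge0$ and numbers $\zeta_{i+1}\in(0,\frac12]$ by
\[
\zeta_i=\frac{j_i}{q+1}+f(\zeta_{i+1})\,.
\]
Then $j_0=q$, and $j_i\le\lfloor q/2\rfloor$ for $i\ge1$. Form an infinite graph from two rays $x_0,x_1,\dots$ and $x'_0,x'_1,\dots$ by adding, for each $i$, exactly $j_i$ \emph{middle} vertices, each joined to $x_i$ and $x_i'$. All its degrees are at most $q+1$.

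Put $\kappa=2\sqrt q/(q+1)<1$, and define
\[
\psi_0=1\,,\qquad\psi_i=\frac{\sqrt q}{q-(q-1)\zeta_i}\,\psi_{i-1}\le\kappa\,\psi_{i-1}\,.
\]
Let $\psi$ equal $\psi_i$ at $x_i$ and $x'_i$, and $\kappa\psi_i$ at the middle vertices between them. Then $\sum_v\psi(v)\le C$. We claim that
\begin{equation}\label{eq:psi}
(q-1+\deg v)\,\psi(v)=\sqrt q\sum_{w\sim v}\psi(w)\qquad\text{for all }v\,.
\end{equation}
At a middle vertex this is the definition of $\kappa$. Note that $\sqrt q\,\psi_{i+1}/\psi_i=1+(q-1)f(\zeta_{i+1})$. So at $x_i$ with $i\ge1$, the right side divided by $\psi_i$ is
\[
\frac{2q\,j_i}{q+1}+\bigl(q-(q-1)\zeta_i\bigr)+\bigl(1+(q-1)f(\zeta_{i+1})\bigr)=q+1+j_i\,,
\]
as required. At $x_0$ the second term, which equals $1$, is absent, and the degree is $j_0+1$. This proves~\eqref{eq:psi}.

Let $\cH$ be the subgraph induced by the levels $i\le L$. Apply $(q-1)I+\Delta_\cH-\sqrt qA_\cH$ to the restriction of $\psi$. The result vanishes except at $x_L$ and $x'_L$, where it equals $\sqrt q\,\psi_{L+1}-\psi_L>0$. By Perron--Frobenius, the lowest eigenvector of this matrix is positive, and pairing it with $\psi$ shows that the lowest eigenvalue is positive. The other sign in~(a) follows by taking absolute values in the quadratic form.

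For~(b), put $\phi(u,v)=\sqrt q\,\psi(v)-\psi(u)$ on directed edges of the infinite graph. By~\eqref{eq:psi},
\[
\sum_{w\sim v,\ w\ne u}\phi(v,w)=\sqrt q\,\phi(u,v)\,,\qquad\sum_{w\sim x_0}\phi(x_0,w)=q-1\,.
\]
Hence the sum of $\phi$ over the last edges of all nonbacktracking paths of length $j$ from $x_0$ is $(q-1)q^{(j-1)/2}$. Since $\phi(u,v)\le\sqrt q\,\psi(v)$ and $\psi$ is summable, some edge is the last edge of at least $cq^{j/2}$ of these paths. If $j\le L$, the paths lie in $\cH$.

Any nonbacktracking path in $\cH$ can be continued through an exit within three more steps. Indeed, every middle vertex has an exit, and a vertex with no exit has both a middle neighbor and a neighbor on its ray. Applying this for $j=3,6,\dots,3\lfloor L/3\rfloor$ gives the set $J$.
\end{proof}

\subsection{Planting in a Ramanujan graph}
Let $\mu_{\mathrm{KM}}$ be the Kesten--McKay measure, the spectral measure of the $(q+1)$-regular tree.

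\begin{lemma}\label{lem:host}
There are simple $(q+1)$-regular graphs $\cG_n$ on $n$ vertices, for all large even $n$, that converge locally to the tree, whose eigenvalues $\lambda_2\ge\dots\ge\lambda_n$ lie in $(-2\sqrt q,2\sqrt q)$, and such that
\begin{equation}\label{eq:trace}
\frac1n\sum_{i\ge2}\frac1{2\sqrt q\mp\lambda_i}\longrightarrow\int\frac{d\mu_{\mathrm{KM}}(\lambda)}{2\sqrt q\mp\lambda}<\infty\,.
\end{equation}
\end{lemma}

\begin{proof}
Take a uniformly random simple regular graph. With probability tending to $1$, it has few short cycles, and by~\cite[Theorem~1.1]{HMY} it satisfies
\[
|\lambda_i-\gamma_i|\le Cn^{-2/3+1/10}\min\{i,n-i+1\}^{-1/3}\qquad(2\le i\le n)\,,
\]
where $\gamma_i$ is defined by $\mu_{\mathrm{KM}}([\gamma_i,\infty))=(i-\frac12)/(n-1)$. By~\cite[Theorem~1.2]{HMY}, each of $n^{2/3}(\lambda_2-2\sqrt q)$ and $n^{2/3}(-\lambda_n-2\sqrt q)$ converges in law to a positive multiple of a Tracy--Widom$_1$ variable, which is negative with probability about $0.83$. So for a small fixed $\varepsilon>0$, with probability at least $\frac12$ we also have $|\lambda_i|\le2\sqrt q-\varepsilon n^{-2/3}$ for all $i\ge2$. Let $\cG_n$ be a graph with all these properties.

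Consider the upper sign in~\eqref{eq:trace}; the other is symmetric. The terms with $i\le n^{1/4}$ contribute $O(n^{-1/12})$. For the rest, $2\sqrt q-\gamma_i\asymp(i/n)^{2/3}$, so $2\sqrt q-\lambda_i=(1+o(1))(2\sqrt q-\gamma_i)$ uniformly in $i$. The resulting Riemann sums converge to the integral.
\end{proof}

Fix $\cH$ as in Lemma~\ref{lem:core} and an integer $R\ge1$. Let $\cK$ be the subgraph of $\cH^*$ induced by the vertices within distance $R$ of $\cH$. Number the edges of $\cH^*$ leaving $\cK$ by $1,\dots,r$, and call them \emph{boundary edges}. Each exit has $q^R$ boundary edges descending from it.

Choose independent uniform directed edges $e_i=(u_i,v_i)$ of $\cG_n$, for $1\le i\le r$. With probability $1-o(1)$ they are vertex-disjoint. In that case, delete them and add two copies of $\cK$. Attach the $i$-th boundary edge of the first copy to $v_i$, and that of the second copy to $u_i$. This gives a simple $(q+1)$-regular graph $\cG'$ on $n'=n+2|\cK|$ vertices.

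\begin{proposition}\label{prop:plant}
With probability $1-o(1)$ as $n\to\infty$, the graph $\cG'$ is connected, non-bipartite and Ramanujan.
\end{proposition}

\begin{proof}
Fix a sign, and put $Q=2\sqrt q\,I\mp A_{\cG_n}$ and $Q'=2\sqrt q\,I\mp A_{\cG'}$. The matrix $Q$ is invertible. It has one negative eigenvalue for the upper sign, and none for the lower sign. It suffices to show the same for $Q'$.

Let $V_0=\{u_i,v_i:i\le r\}$. We first find the limit of the $V_0\times V_0$ block of $Q^{-1}$. For $\eta\ge0$, let $\mathsf R_\eta$ be the inverse of $Q+\eta I$ on functions of mean zero, extended by zero on the constants. The entries of $Q^{-1}-\mathsf R_0$ are $O(1/n)$. The matrix $\mathsf R_0-\mathsf R_\eta$ is positive semidefinite. By~\eqref{eq:trace} and local convergence, its normalized trace tends to $0$ as $n\to\infty$ and then $\eta\to0$. Each vertex of $V_0$ is uniformly distributed. So in the same double limit, the diagonal entries of $\mathsf R_0-\mathsf R_\eta$ on $V_0$ tend to $0$ in probability, and hence so does its whole $V_0\times V_0$ block.

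For fixed $\eta>0$, the operator $\mathsf R_\eta$ is approximated in norm, uniformly in $n$, by polynomials in $A_{\cG_n}$ multiplied by $\Pi$. The neighborhoods of the $e_i$ of any fixed radius are disjoint trees with probability $1-o(1)$. It follows that the $V_0\times V_0$ block of $Q^{-1}$ converges in probability to the direct sum of $r$ copies of the Green's matrix of the tree on an edge, namely
\[
\frac1{q-1}\begin{pmatrix}\sqrt q&\pm1\\\pm1&\sqrt q\end{pmatrix}=\begin{pmatrix}\sqrt q&\mp1\\\mp1&\sqrt q\end{pmatrix}^{-1}.
\]

Let $Q_1$ be the principal submatrix of $Q$ on the complement of $V_0$. By the above, with probability $1-o(1)$ the matrix $Q_1$ is invertible, and its Schur complement in $Q$ is close to a direct sum of the positive definite matrices $\bigl(\begin{smallmatrix}\sqrt q&\mp1\\\mp1&\sqrt q\end{smallmatrix}\bigr)$. By additivity of inertia, $Q_1$ has as many negative eigenvalues as $Q$.

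The matrix $Q_1$ is also a principal submatrix of $Q'$. Its Schur complement there is indexed by $V_0$ and the two copies of $\cK$. Deleting the edges $e_i$ removes the entries $\mp1$ above. So this Schur complement converges to two copies of the following matrix: restrict $2\sqrt q\,I\mp A_{\cH^*}$ to the vertices within distance $R+1$ of $\cH$, and replace the diagonal entries at distance $R+1$ by $\sqrt q$.

Eliminate the tree vertices of this matrix from the outside in. Each pivot is $\sqrt q$, because $2\sqrt q-q/\sqrt q=\sqrt q$. What remains is
\[
2\sqrt q\,I-q^{-1/2}\bigl((q+1)I-\Delta_\cH\bigr)\mp A_\cH=q^{-1/2}\bigl((q-1)I+\Delta_\cH\mp\sqrt q\,A_\cH\bigr)\,,
\]
which is positive definite by Lemma~\ref{lem:core}(a). So with probability $1-o(1)$, the matrix $Q'$ is invertible and has as many negative eigenvalues as $Q_1$, and thus as $Q$.
\end{proof}

\subsection{Lower bounds}
We start the walk at the vertex $x_0$ in the first copy of $\cK$.

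\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:graphs}(iii)}}]
Let $L$ be arbitrary, take $R=1$, and let $\cG'$ be Ramanujan as in Proposition~\ref{prop:plant}. Let $t=\lceil\log_qn'\rceil+s$, with $n$ so large that $t\ge L+3$. For each $j\in J$, at least $cq^{j/2}$ paths leave $\cH$ for the first time at step $j$ through $a_j$. Each of the $q^{t-j}$ continuations of $a_j$ carries all of these paths to a common endpoint. The square of a sum of nonnegative terms is at least the sum of their squares, so
\[
\sum_yA_t(x_0,y)^2\ge\sum_{j\in J}c\,q^j\cdot q^{t-j}\ge cLq^t\,.
\]
The squared $L^2(\pi)$-distance is therefore at least $cLq^{-s}-1$, and $L$ was arbitrary.
\end{proof}

\begin{proof}[\textbf{\emph{Proof of the lower bound in Theorem~\ref{thm:graphs}(ii)}}]
Fix $s$, and take $L=s+2$, $R=s+3$ and $t=\lceil\log_qn'\rceil+s$. Then $|J|\ge s/3$, and $q^sn\le q^t\le2q^{s+1}n$ for large $n$. All expectations below are over the choice of $e_1,\dots,e_r$.

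Let $B_m(e,y)$ count the nonbacktracking continuations of the directed edge $e$ by $m$ steps in $\cG_n$ that end at $y$. Let $w_i(\ell)$ count the nonbacktracking paths of length $\ell$ from $x_0$ in $\cH^*$ that end with the $i$-th boundary edge; it vanishes for $\ell\le R$. For a vertex $y$ of $\cG_n$, put
\[
Z_i(y)=\sum_{\ell\le t}w_i(\ell)\,B_{t-\ell}(e_i,y)\,.
\]
For fixed $y$, these variables are independent over $i$.

We first compare $\sum_iZ_i$ with the walk on $\cG'$. That walk leaves $\cK$ by time $t$ with probability $1-o(1)$. After leaving through the $i$-th boundary edge, it agrees with the NBRW on $\cG_n$ from $e_i$ until the latter crosses a deleted edge. For this to happen, the latter must either visit an endpoint of some $e_{i'}$ with $i'\ne i$, or return to $v_i$. The first event has expected probability $O(rt/n)$. If the ball of radius $g$ about $v_i$ is a tree, then by~\eqref{eq:return} the second has probability at most $\sum_{m>g}2(m+1)q^{-m/2}+O(t/n)$. By local convergence, both are negligible. Hence, setting $D_{\cG'}(s)=0$ when $\cG'$ is undefined,
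\begin{equation}\label{eq:couple}
\E D_{\cG'}(s)\ge\frac1{2S_t}\sum_{y\in\cG_n}\E\Bigl|\sum_iZ_i(y)-\frac{S_t}{n'}\Bigr|-o(1)\,.
\end{equation}

Fix $y$. We need two estimates. First, $\E B_m(e_i,y)=q^m/n$ by stationarity, so
\begin{equation}\label{eq:sparse}
\P(Z_i(y)\ne0)\le\sum_{\ell>R}q^{t-\ell}/n\le2q^{s+1-R}\le\tfrac12\,.
\end{equation}
Second,
\begin{equation}\label{eq:hit}
\P\bigl(B_m(e_i,y)\ge1\bigr)\ge c\,q^m/n\qquad\text{whenever }q^m\le n\,.
\end{equation}
To see this, let $E_\ell$ be the number of directed edges of $\cG_n$ that end some nonbacktracking path of length $\ell$ from $y$. By reversal, the probability in~\eqref{eq:hit} is $E_{m+1}/((q+1)n)$. Theorem~\ref{thm:graphs}(i) gives $E_\ell\ge n/2$ at $\ell=\lceil\log_qn\rceil+s_0$, for a constant $s_0=s_0(q)\geq1$. Since $E_{\ell+1}\le qE_\ell$ for every $\ell\geq1$, we get $E_{m+1}\ge cq^m$.

Let $Z'_i$ be independent copies of $Z_i=Z_i(y)$. By symmetrization and Khintchine's inequality, for any constant $a$,
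\[
\E\Bigl|\sum_iZ_i-a\Bigr|\ge\tfrac12\,\E\Bigl|\sum_i(Z_i-Z'_i)\Bigr|\ge c\,\E\Bigl(\sum_i(Z_i-Z'_i)^2\Bigr)^{1/2}.
\]
Let $J_i$ be the set of $j\in J$ such that the $i$-th boundary edge descends from $a_j$. For $j\in J_i$ we have $w_i(j+R)\ge cq^{j/2}$. Thus $(Z_i-Z'_i)^2\ge cV_i$, where
\[
V_i=\one\{Z'_i=0\}\sum_{j\in J_i}q^j\,\one\{B_{t-j-R}(e_i,y)\ge1\}\,.
\]
The $V_i$ are independent and bounded by $Cq^s$. By~\eqref{eq:sparse} and~\eqref{eq:hit}, their sum $V$ satisfies
\[
\E V\ge c\sum_{j\in J}q^R\cdot q^j\cdot\frac{q^{t-j-R}}n\ge c\,s\,q^s\,.
\]
Therefore $\E V^2\le(\E V)^2+Cq^s\,\E V\le C(\E V)^2$, and H\"older's inequality gives
\[
\E\sqrt V\ge(\E V)^{3/2}(\E V^2)^{-1/2}\ge c\sqrt s\,q^{s/2}\,.
\]
Inserting this in~\eqref{eq:couple}, and using $S_t\le Cq^sn$, we find that $\E D_{\cG'}(s)\ge c\sqrt s\,q^{-s/2}-o(1)$. Since $D_{\cG'}(s)\le1$, Proposition~\ref{prop:plant} shows that for all large even $n$ some choice of the $e_i$ makes $\cG'$ a non-bipartite Ramanujan graph with $D_{\cG'}(s)\ge\frac c2\sqrt s\,q^{-s/2}$.
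\end{proof}

\end{document}
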